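# An Averaged Gauss-Newton forecaster with optimal regret and almost linear running time for online logistic regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online logistic regression with $n$ observations in dimension $d$, the Bayesian mixture attains the optimal regret $O(d\ln(Bn))$ against parameters of norm at most $B$. Its fastest published implementation has complexity $\tilde O(B^3n^5)$, while the known Newton-type forecasters have a regret at least linear in $B$. We show that the optimal regret can be reached in almost linear time. For every $\varepsilon>0$, we build a randomized forecaster with expected regret $O(\varepsilon^{-1}d\ln(Bn))$ on every fixed sequence. It performs $O(nd^2+n^{1+\varepsilon}d)$ operations, plus a term $n^{\varepsilon}\,\mathrm{poly}(d,\ln(Bn))$. A variant has the same regret with high probability against adaptive data, in time $n^{1+\varepsilon}\mathrm{poly}(d,\ln(Bn))$. Both run a recursion with an enlarged Gauss-Newton step around an averaged estimate that is seldom refreshed.

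## 1 Introduction

This paper deals with the sequential prediction of binary labels through the logistic model
$$p_\theta(y\mid x)=\sigma(y\,x^T\theta),\qquad \sigma(z)=\frac1{1+e^{-z}},$$
where $x,\theta\in\mathbb R^d$ and $y\in\{-1,1\}$. At each round $t=1,\dots,n$, a forecaster reads $x_t$, announces a law $p_t$ on $\{-1,1\}$, and then reads $y_t$. No probabilistic assumption is made on the data. Its performance is measured by the regret
$$\mathcal R_n=\sum_{t=1}^n-\ln p_t(y_t)-\min_{\|\theta\|\le B}\sum_{t=1}^n-\ln p_\theta(y_t\mid x_t).$$

The model is used from bio-assay (Berkson, 1944) to click prediction (McMahan and Streeter, 2012), and its regret has a long history. The Online Newton Step of Hazan et al. (2007) gives $O(de^B\ln n)$. Hazan et al. (2014) prove that a forecaster restricted to the model cannot have a regret both logarithmic in $n$ and polynomial in $B$. Kakade and Ng (2005) and Foster et al. (2018) obtain $O(d\ln(Bn))$ with Bayesian mixtures. Foster et al. (2018) and Shamir (2020) give lower bounds showing that the logarithms in $B$ and in $n$ are needed, and we call this order optimal.

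Mixtures are, however, expensive, and Foster et al. (2018) pose the design of a fast algorithm as an open problem. Jézéquel et al. (2020) propose AIOLI, whose rounds cost about $d^2$ operations but whose regret is $O(dB\ln(Bn))$. They leave open whether the optimal order can be reached. The multiclass methods of Jézéquel et al. (2021) and Agarwal et al. (2022) keep the factor $B$. Di Gennaro et al. (2026) return to the mixture and lower its complexity from $O(B^{18}n^{37})$ to $\tilde O(B^3n^5)$, with $d$ treated as a constant. They ask for an implementation whose cost is robust to $B$.

We obtain the optimal order with a cost almost linear in $n$ and polylogarithmic in $B$. Our recursion resembles the Averaged Stochastic Gauss-Newton algorithm that Cénac et al. (2020) designed for nonlinear regression. That algorithm moves a fast iterate with a step larger than Newton's, builds its matrix at a slow averaged iterate, and feeds this matrix with random rank-one terms. We adapt the enlarged step to prediction, in the form
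$$\theta_t=\overline\theta-80\eta\,\Gamma G .$$
Here $\overline\theta$ and $\Gamma$ estimate the mean and the covariance of a posterior with learning rate $\eta$, and $G$ is the sum of the gradients received since they were computed. The enlarged step makes every move of the posterior decrease the regret. This is what limits the number of expensive refreshments.

Several other ingredients are borrowed.

- Mixtures with a learning rate below one go back to Vovk (1998) and Zhang (2006).
- Correcting a forecast with the leverage of $x_t$ is an idea of AIOLI.
- Restarts paid for by negative regret appear in Luo et al. (2018) and Zimmert et al. (2022).
- Keeping a term with probability proportional to its leverage is online row sampling (Cohen et al., 2016). Self-normalized rank-one updates are used by Cai et al. (2026).
- Voting with random points is used by Sayedi et al. (2010). Narayanan and Rakhlin (2017) and Lee et al. (2019) track posteriors by sampling.

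Section 2 describes the framework and the algorithms. Section 3 states the results, and Section 4 compares them with earlier ones. The proofs are gathered in Section 5. They rely on general facts about the logistic loss and log-concave laws, collected in Section 6.

## 2 Framework

### 2.1 The model

Write $\ell(z)=\ln(1+e^{-z})$, $\ell_t(\theta)=\ell(y_tx_t^T\theta)$ and $\|v\|_A^2=v^TAv$. We use the following assumptions.

**(H1)** The numbers $n\ge2$, $B>0$ and $R>0$ are known, and $\|x_t\|\le R$ for all $t$.

**(H2)** The sequence $(x_t,y_t)_{t\le n}$ is arbitrary, but is fixed independently of the random draws of the forecaster.

Assumption **(H1)** is in force throughout, whereas **(H2)** is needed only for the fastest version. Arithmetic operations, comparisons, elementary functions and standard random draws have unit cost.

Our algorithms compute a preliminary forecast $\hat p_t$ and announce
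$$p_t=\Big(1-\frac1n\Big)\hat p_t+\frac1{2n}.$$
With $\hat\ell_t=\min\{-\ln\hat p_t(y_t),\ln(2n)\}$, this ensures that
$$-\ln p_t(y_t)\le\hat\ell_t+\frac2n. \tag{1}$$
For $m\in\mathbb R$ and $v\in[0,1]$, we denote by $P_{m,v}$ the law on $\{-1,1\}$ given by
$$P_{m,v}(y)\propto\sigma(ym)\exp\big(v\,\sigma(-ym)^2\big).$$

### 2.2 Construction of the forecaster

Let $\pi_0=\mathcal N(0,B^2I_d)$. For a convex Lipschitz function $U$, set
$$F(U)=-\frac1\eta\ln\int e^{-\eta U}d\pi_0,\qquad \pi_U\propto e^{-\eta U}\pi_0 .$$
When $U$ is the cumulative loss, $F(U)$ exceeds the loss of the best parameter by $O(\eta^{-1}d\ln(Bn))$. We therefore want to predict with a loss smaller than the increments of $F$, while sampling from $\pi_U$ as little as possible.

When $x_t^T\theta$ has a bounded variance under $\pi_U$, the fast iterate and this variance suffice to predict. The matrix $\eta\Gamma$ then plays the role of the inverse Gauss-Newton matrix.

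When the variance is large, we need the tail of $x_t^T\theta$. The ordinary mixture would have to resolve probabilities as small as $1/n$. With learning rate $\eta$, only those above roughly $n^{-3\eta}$ matter, and a small sample detects them.

Finally, each refreshment of the sample lowers our regret bound by a fixed amount $\gamma$. After enough refreshments, these savings cover the entire regret of a cruder Gauss-Newton forecaster, which finishes the sequence without sampling.

### 2.3 The algorithms

We begin with the cruder forecaster. Let
$$r=96\ln(2n)\Big(1+d\ln\Big(1+\frac{nB^2R^2}{d}\Big)\Big).$$

**Definition 2.1 (Restarted Gauss-Newton forecaster).** The rounds are grouped into phases and renumbered from $1$ in each phase. A phase starts from $\tilde\theta_0=0$ and $S_0=B^{-2}I_d$. At round $i$, let $m_i=x_i^T\tilde\theta_{i-1}$ and $s_i=\|x_i\|_{S_{i-1}^{-1}}$.

- If $s_i\le1$, take $\hat p_i=P_{m_i,s_i^2/2}$. Then set $c_i=\ell_i(\tilde\theta_{i-1})$, $g_i=\nabla\ell_i(\tilde\theta_{i-1})$ and $a_i=\sqrt{\ell''(m_i)/(6r)}\;x_i$.
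- If $s_i>1$, let $\hat p_i$ give probability one to $\operatorname{sign}(m_i)$, with $\operatorname{sign}(0)=1$, and set $c_i=0$. If the prediction is right, set $g_i=a_i=0$. Otherwise set $g_i=-y_ix_i/(2s_i)$ and $a_i=x_i/(s_i\sqrt{6r})$.

Then update $S_i=S_{i-1}+a_ia_i^T$ and, by Riccati's (Sherman-Morrison) formula,
$$S_i^{-1}=S_{i-1}^{-1}-\frac{S_{i-1}^{-1}a_ia_i^TS_{i-1}^{-1}}{1+a_i^TS_{i-1}^{-1}a_i},\qquad \tilde\theta_i=\tilde\theta_{i-1}-S_i^{-1}g_i .$$
The phase ends as soon as $E_i(\tilde\theta_i)\ge r^2$, where
$$E_i(\theta)=B^{-2}\|\theta\|^2+\sum_{j\le i}\big(a_j^T(\theta-\tilde\theta_{j-1})\big)^2 .$$

For the main algorithm, fix $\eta\in(0,10^{-10}]$ and put
$$s_0=2500,\qquad K=\big\lceil\ln(n^{3\eta}/\eta)\big\rceil,\qquad \gamma=\frac{e^{-K}}{10},\qquad J=\Big\lceil\frac{r^2}{4\gamma}\Big\rceil .$$
The sample sizes $N_0$ and $N$ and the accuracy of the sampler are specified in Lemma 5.1.

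**Definition 2.2 (Averaged Gauss-Newton forecaster).** Start from $U=0$. The rounds are grouped into epochs. At the beginning of an epoch, let $\pi=\pi_U$; this law stays fixed during the epoch. Draw $N_0$ points from $\pi$, and let $\overline\theta$ and $\Gamma$ be their empirical mean and covariance. Draw $N$ further points $\vartheta_1,\dots,\vartheta_N$, and set $G=0$. Round $t$ proceeds as follows.

1. Compute $\theta_t=\overline\theta-80\eta\Gamma G$, $m_t=x_t^T\theta_t$ and $s_t=\|x_t\|_\Gamma$.

2. If $s_t\le s_0$, the round is *narrow*. Take $\hat p_t=P_{m_t,40\eta s_t^2}$, and then set
$$c_t=\ell_t(\theta_t),\qquad g_t=\nabla\ell_t(\theta_t),\qquad \tau_t=\ell''(m_t)\,s_t^2/s_0^2 .$$

3. If $s_t>s_0$, the round is *wide*. Let $\hat y_t=\operatorname{sign}(x_t^T\overline\theta)$. For $1\le k\le K$, let $q_k$ be the $\lceil e^{-k}N\rceil$-th smallest of the numbers $\hat y_tx_t^T\vartheta_j$. Choose $k^*$ maximizing $e^{-k}\sigma(-q_k)$, and take
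$$\hat p_t(-\hat y_t)=\omega_t:=\tfrac18e^{-k^*}\sigma(-q_{k^*}).$$
Set $c_t=0$ and $g_t=0$. If $y_t=\hat y_t$, set $\tau_t=\sigma(-q_{k^*})$. Otherwise the round is a *miss*, and $\tau_t=1$.

4. Let $b_t(\theta)=\ell_t(\theta)-c_t-g_t^T(\theta-\theta_t)$, a nonnegative convex function. With the weight $w_t$ defined below, update
$$G\leftarrow G+g_t,\qquad U\leftarrow U+c_t+g_t^T(\,\cdot-\theta_t)+w_tb_t .$$

5. Close the epoch if $\|G\|_\Gamma\ge1$, or if the sum of the $w_t\tau_t$ over the epoch is at least $1$.

Once $J$ epochs have been closed, the remaining rounds are handled by the forecaster of Definition 2.1.

In the **full version**, $w_t=1$. In the **sparse version**, $w_t=0$ if $\tau_t<1/n$. Otherwise, $w_t=1/\tau_t$ with probability $\tau_t$ and $w_t=0$ with probability $1-\tau_t$, using a fresh draw.

In the sparse version, each epoch adds to $U$ an affine function and at most one random term with a rank-one Hessian. In both versions, $w_t\tau_t\le1$, and a miss has weight $1$ and closes its epoch.

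## 3 Regret and complexity results

### 3.1 Results on the averaged forecaster

Set
$$\mathcal B_\eta=\frac1{2\eta}\Big(1+d\ln\Big(1+\frac{\eta nB^2R^2}{4d}\Big)\Big),\qquad Q_\eta=\eta^{-1}n^\eta d\ln(n+BR).$$
For $\eta=1$, $\mathcal B_\eta$ is the usual bound for the exact Gaussian mixture. Below, $c$ denotes an absolute constant.

**Theorem 3.1.** *Under **(H1)** and **(H2)**, the sparse version satisfies*
$$\mathbb E[\mathcal R_n]\le\mathcal B_\eta+5 .$$
*Its total number of operations is*
$$O\big(nd^2+n^{1+3\eta}d\,\eta^{-1}\ln(n/\eta)\big)+Q_\eta^{\,c}.$$

At the price of a higher power of $d$ per round, **(H2)** can be removed.

**Theorem 3.2.** *Assume **(H1)**, and let $x_t$ and $y_t$ depend in any way on the past draws of the forecaster. With probability at least $1-n^{-2}$, the full version satisfies*
$$\mathcal R_n\le\mathcal B_\eta+5 .$$
*It performs at most $nQ_\eta^{\,c}$ operations.*

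A constant learning rate gives the results announced above.

**Corollary 3.1.** *There is an absolute constant $C$ such that, for every $\varepsilon\in(0,1)$, a suitable $\eta$ gives the regret bound*
$$\frac C\varepsilon\Big(1+d\ln\Big(1+\frac{nB^2R^2}{d}\Big)\Big)$$
*in both theorems. Up to a factor depending only on $\varepsilon$, the running times are*
$$nd^2+n^{1+\varepsilon}d+n^\varepsilon\big(d\ln(n+BR)\big)^c\qquad\text{and}\qquad n^{1+\varepsilon}\big(d\ln(n+BR)\big)^c,$$
*for the sparse and the full version respectively.*

### 3.2 Result on the restarted forecaster

The last stage of the algorithm needs only the following rough bound.

**Proposition 3.1.** *Under **(H1)**, on any sequence of at most $n$ rounds, the forecaster of Definition 2.1 satisfies*
$$\sum_t\big(\hat\ell_t-\ell_t(\theta)\big)\le\frac{r^2}{4}\qquad\text{for all }\|\theta\|\le B.$$
*Each round costs $O(d^2)$ operations.*

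## 4 Comparison with earlier forecasters

As in Di Gennaro et al. (2026), the complexities below treat $d$ and $R$ as constants and omit logarithmic factors.

| Forecaster | Regret | Total complexity |
|---|---|---|
| Hazan et al. (2007) | $de^B\ln n$ | $n$ |
| Jézéquel et al. (2020) | $dB\ln(Bn)$ | $nB^2$ |
| Foster et al. (2018) | $d\ln(Bn)$ | $B^{18}n^{37}$ |
| Di Gennaro et al. (2026) | $d\ln(Bn)$ | $B^3n^5$ |
| Corollary 3.1, any fixed $\varepsilon$ | $d\ln(Bn)$ | $n^{1+\varepsilon}$ |

Reading the data already takes $nd$ operations, so the exponent of $n$ is optimal up to $\varepsilon$. Once $n$ exceeds a fixed polynomial in $d$ and $\ln(BR)$, and for $\varepsilon\le1/2$, the sparse version costs $O(d^2+n^\varepsilon d)$ per round on average. This is the cost of a Riccati update, apart from the term $n^\varepsilon d$.

These statements concern orders of magnitude. The numerical constants are very large and have not been optimized, the exponent $c$ is inherited from a general-purpose sampler, and we report no simulations. We do not know whether the factor $n^\varepsilon$ can be removed, nor whether the cost of the sparse version can be achieved against adaptive data.

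## 5 Proofs

### 5.1 Proofs of Theorems 3.1 and 3.2

Let $\mu$ and $\Sigma$ be the mean and the covariance of the law $\pi$ of an epoch. For $x\ne0$, let $q_k(x)$ be the $\lceil e^{-k}N\rceil$-th smallest of the numbers $x^T\vartheta_j$. The epoch is called *good* if
$$\tfrac12\Sigma\preceq\Gamma\preceq2\Sigma,\qquad \|\overline\theta-\mu\|^2_{\Sigma^{-1}}\le2\eta\gamma, \tag{2}$$
and if
$$\tfrac12e^{-k}\le\pi\big(x^T\theta\le q_k(x)\big)\le2e^{-k},\qquad 1\le k\le K. \tag{3}$$
In the full version, (3) is required for all $x\neq0$. In the sparse version, it is required for the nonzero vectors among $\pm x_1,\dots,\pm x_n$.

**Lemma 5.1.** *One can take $N_0$ polynomial in $Q_\eta$, and $N=O(\eta^{-1}n^{3\eta}\ln(n/\eta))$ in the sparse version or $d$ times more in the full version, so that each epoch is good with conditional probability at least $1-n^{-3}$. The sampling of one epoch needs a number of operations and of evaluations of $U$ and $\nabla U$ polynomial in $Q_\eta$.*

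*Proof.* Suppose first that the draws are exact. The coordinates of $\Sigma^{-1/2}(\theta-\mu)$ are log-concave with variance one, so they have exponential tails by Lemma 6.3. Truncate them at a logarithmic level and apply Hoeffding's inequality. For $N_0$ polynomial in $d$, $1/(\eta\gamma)$ and $\ln n$, all their empirical moments of orders one and two are within $\sqrt{\eta\gamma}/d$ of their expectations, with probability at least $1-n^{-3}/3$. This implies (2).

Next, apply Theorem 6.2 with $p=e^{-K}$. In the full version we apply it to half-spaces, whose VC dimension is $d+1$. In the sparse version we apply it, for each of the $2n$ fixed directions, to the nested half-spaces with this normal, and take a union bound. The empirical measure of $\{x^T\theta\le q_k(x)\}$ is at least $e^{-k}$, and that of $\{x^T\theta<q_k(x)\}$ is less than $e^{-k}$. Since $\pi$ gives no mass to hyperplanes, (3) follows with probability at least $1-n^{-3}/3$.

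Finally, each $b_t$ is $R$-Lipschitz and $w_t\le n$. Hence $u\mapsto\eta U(Bu)$ is convex and $2n^2BR$-Lipschitz. We use Theorem 6.1 independently for each draw, with accuracy $n^{-3}/(3(N_0+N))$. ∎

In what follows, $\beta=3\eta$ and
$$M(f)=-\frac1\beta\ln\int e^{-\beta f}d\pi .$$
We put $e_t=0$ if round $t$ is a miss, and otherwise
$$e_t=\tau_t\big(0.9\,\pi(b_t\ge\tau_t)-2\gamma\big).$$

**Lemma 5.2.** *Let $t$ belong to a good epoch. If $t$ is a miss, then $M(b_t)\ge\hat\ell_t+1$. Otherwise $0\le e_t\le\tau_t$ and*
$$\hat\ell_t\le c_t-40\eta\|g_t\|_\Gamma^2+e_t. \tag{4}$$

*Proof.* By (2) and Lemma 6.3, if $x_t\neq0$, the density of $x_t^T\theta$ under $\pi$ is at most $\sqrt2/s_t$.

*Narrow round.* The case $x_t=0$ is immediate. Otherwise, the event $|x_t^T\theta-m_t|\ge s_t/6$ has probability at least $1-\sqrt2/3\ge1/2$. On this event, Lemma 6.1 with $a=s_t/s_0$ gives
$$b_t(\theta)\ge\ell''(m_t)s_t^2\Big(\frac1{6s_0}-\frac1{s_0^2}\Big)\ge\tau_t .$$
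Thus $e_t\ge0.4\,\tau_t$. Lemma 6.2 with $v=40\eta s_t^2\le1$ gives
$$\hat\ell_t\le c_t-40\eta\|g_t\|^2_\Gamma+80\eta s_0^2\tau_t .$$
Since $80\eta s_0^2\le0.05$, inequality (4) follows.

*Wide round with $y_t=\hat y_t$.* Let $Z=\hat y_tx_t^T\theta$, so that $b_t=\ell(Z)$. Since $\ell(z)\ge\sigma(-z)$, we have $b_t\ge\tau_t$ on $\{Z\le q_{k^*}\}$. By (3),
$$e_t\ge\tau_t\big(0.45e^{-k^*}-0.2e^{-K}\big)\ge2\omega_t\ge-\ln(1-\omega_t)\ge\hat\ell_t .$$

*Miss.* With the same $Z$, we now have $e^{-b_t}=\sigma(-Z)$. Let $\omega=\max\{\omega_t,1/(2n)\}$, so that $\hat\ell_t=\ln(1/\omega)$, and let
$$Y=\ln\frac{\sigma(-Z)}{8\omega}\le\ln n .$$
By the choice of $k^*$, $\sigma(-q_k)\le8\omega e^k$ for every $k\le K$. Hence $Y\le k$ on $\{Z\ge q_k\}$, and $\pi(Y>k)\le2e^{-k}$. It follows that $\pi(Y>u)\le2e^{1-u}$ for $0\le u\le K$, and $\pi(Y>u)\le2e^{-K}$ for $u>K$. Therefore
$$\int(e^{\beta Y}-1)_+\,d\pi=\int_0^{\ln n}\beta e^{\beta u}\pi(Y>u)\,du\le\frac{2e\beta}{1-\beta}+2e^{-K}n^\beta\le7\beta. \tag{5}$$

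We now show that $Y$ is very negative with a fixed probability. By (3), $\pi(Z\ge q_1)\ge1-2/e\ge1/4$. By (2) and the choice of $\hat y_t$, the mean of $Z$ is at least $-0.1$ times its standard deviation. Lemma 6.3 then gives $\pi(Z\ge0)\ge1/e-0.1\ge1/4$. With $q^+=\max\{q_1,0\}$, the density bound yields
$$\pi(Z\ge q^++202)\ge\frac14-\frac{202\sqrt2}{2500}\ge\frac18 .$$
The derivative of $z\mapsto\ln\sigma(-z)$ is at most $-1/2$ on $[0,\infty)$, and $Y\le1$ when $Z=q^+$. So $Y\le-100$ on this event. Together with (5), this gives
$$\int e^{\beta Y}d\pi\le1+7\beta-\tfrac18\big(1-e^{-100\beta}\big)\le1-5\beta .$$
Consequently $M(b_t)\ge-\ln(8\omega)+5\ge\hat\ell_t+1$. ∎

The next lemma is where the enlarged step is used. We write $U_t$ for the function $U$ after round $t$.

**Lemma 5.3.** *Let a good epoch consist of the rounds $t_0<t\le t_1$. If it is closed, then*
$$F(U_{t_1})-F(U_{t_0})\ge\sum_{t_0<t\le t_1}\big(\hat\ell_t+(w_t-1)e_t\big)+\gamma .$$
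*If it is interrupted by the horizon, the same holds with $-\gamma$ in place of $\gamma$.*

*Proof.* All sums run over the epoch. Let $G_t$ be the value of $G$ after round $t$, with $G_{t_0}=0$ and $G=G_{t_1}$. By the definition of $\theta_t$,
$$g_t^T(\overline\theta-\theta_t)=80\eta\,g_t^T\Gamma G_{t-1}=40\eta\big(\|G_t\|^2_\Gamma-\|G_{t-1}\|_\Gamma^2-\|g_t\|_\Gamma^2\big).$$
Summing, we obtain
$$U_{t_1}-U_{t_0}=\sum_t\big(c_t-40\eta\|g_t\|_\Gamma^2\big)+40\eta\|G\|_\Gamma^2+f_1+f_2+f_3 .$$
Here $f_1(\theta)=G^T(\theta-\overline\theta)$, and $f_2$ is the sum of the $w_tb_t$ over the rounds that are not misses. The function $f_3$ equals $b_{t_1}$ if $t_1$ is a miss, and $0$ otherwise. By Hölder's inequality with three equal exponents,
$$F(U_{t_1})-F(U_{t_0})\ge\sum_t\big(c_t-40\eta\|g_t\|_\Gamma^2\big)+40\eta\|G\|_\Gamma^2+M(f_1)+M(f_2)+M(f_3). \tag{6}$$

The closing rule ensures that $\|G\|_\Gamma\le1+s_0$, so $\beta\|G\|_\Sigma\le1/2$. By Lemma 6.3 and (2),
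$$M(f_1)\ge G^T(\mu-\overline\theta)-6\beta\|G\|^2_\Sigma\ge-\eta\|G\|^2_\Gamma-\frac{\|\mu-\overline\theta\|^2_{\Gamma^{-1}}}{4\eta}-36\eta\|G\|_\Gamma^2\ge-37\eta\|G\|_\Gamma^2-\gamma .$$

Next, $f_2\ge X:=\sum' w_t\tau_t\mathbf 1_{\{b_t\ge\tau_t\}}$, where $\sum'$ omits the miss. The closing rule gives $0\le X\le2$. Hence
$$M(f_2)\ge\frac1\beta\int(1-e^{-\beta X})\,d\pi\ge0.9\int X\,d\pi={\sum}'w_t(e_t+2\gamma\tau_t).$$

If $t_1$ is a miss, Lemma 5.2 gives $M(f_3)\ge\hat\ell_{t_1}+2\gamma w_{t_1}\tau_{t_1}$. Substituting these bounds and (4) into (6), we get
$$F(U_{t_1})-F(U_{t_0})\ge\sum_t\big(\hat\ell_t+(w_t-1)e_t\big)+2\gamma\sum_tw_t\tau_t+3\eta\|G\|^2_\Gamma-\gamma .$$
In a closed epoch, $\sum_tw_t\tau_t\ge1$ or $\|G\|_\Gamma\ge1$. Since $3\eta\ge2\gamma$, the result follows. ∎

*Proof of the regret bounds.* Let $T$ be the last round played before the switch to Definition 2.1 and before the first epoch that is not good. If neither occurs, $T=n$. Let $J_T$ be the number of epochs closed by round $T$. Since $F(U_0)=0$, Lemma 5.3 gives
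$$\sum_{t\le T}\hat\ell_t\le F(U_T)+\sum_{t\le T}(1-w_t)e_t-\gamma J_T+\gamma. \tag{7}$$

Fix $\theta$ with $\|\theta\|\le B$. Let $\rho=\mathcal N\big(\theta,\frac{B^2}{1+a}I_d\big)$, where $a=\eta nB^2R^2/(4d)$. The Gibbs variational inequality gives
$$F(U_T)\le\int U_T\,d\rho+\eta^{-1}\mathrm{KL}(\rho\,\|\,\pi_0).$$
Moreover,
$$\mathrm{KL}(\rho\,\|\,\pi_0)\le\frac12+\frac d2\Big(\ln(1+a)-\frac a{1+a}\Big),$$
and, since $\ell''\le1/4$,
$$\sum_{t\le T}\Big(\int\ell_t\,d\rho-\ell_t(\theta)\Big)\le\frac{nB^2R^2}{8(1+a)}=\frac{d}{2\eta}\,\frac{a}{1+a}.$$
As $U_T=\sum_{t\le T}\big(\ell_t+(w_t-1)b_t\big)$, inequality (7) becomes
$$\sum_{t\le T}\big(\hat\ell_t-\ell_t(\theta)\big)\le\mathcal B_\eta+1-\gamma J_T+D,\qquad D=\sum_{t\le T}(w_t-1)\Big(\int b_t\,d\rho-e_t\Big).$$

Suppose that all epochs are good. If $T<n$, then $J_T=J$. By Proposition 3.1, the remaining rounds then contribute at most $r^2/4\le\gamma J_T$. Thus, in all cases where every epoch is good,
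$$\sum_{t\le n}\big(\hat\ell_t-\ell_t(\theta)\big)\le\mathcal B_\eta+1+D. \tag{8}$$
There are at most $n$ epochs, so by Lemma 5.1 they are all good with probability at least $1-n^{-2}$.

In the full version $D=0$, and (8) holds for all $\|\theta\|\le B$ simultaneously. With (1), this proves the regret bound of Theorem 3.2.

In the sparse version, take for $\theta$ a minimizer in the definition of $\mathcal R_n$. It is deterministic by **(H2)**. Condition on everything that precedes the draw of $w_t$. This determines the event $\{t\le T\}$ as well as $b_t$, $e_t$ and $\tau_t$. On this event $\int b_t\,d\rho$ is bounded by a deterministic constant, by (2) and the Lipschitz bound on $U$.

If $\tau_t\ge1/n$, the conditional mean of $w_t$ is $1$, so the $t$-th term of $D$ has conditional mean zero. If $\tau_t<1/n$, this term is at most $e_t\le1/n$. Hence $\mathbb E[D]\le1$.

If some epoch is not good, (8) still holds after adding $n\ln(2n)$ to its right-hand side, because $\hat\ell_t\le\ln(2n)$ and $\ell_t\ge0$. This adds at most $\ln(2n)/n\le1$ to the expectation. With (1), we obtain $\mathbb E[\mathcal R_n]\le\mathcal B_\eta+5$. ∎

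*Proof of the complexity bounds.* Apart from sampling, a narrow round costs $O(d^2)$. A wide round costs $O(d^2+Nd)$, since the $q_k$ are obtained by linear-time selection in lists of geometrically decreasing sizes. A round after the switch costs $O(d^2)$.

There are at most $J$ epochs, and $J$ is polynomial in $Q_\eta$. In the sparse version, $U$ is an affine function plus at most $J$ terms $w_tb_t$, so one evaluation of $U$ or $\nabla U$ costs $O(Jd)$. In the full version it costs $O(nd)$. Lemma 5.1 then gives both bounds. ∎

### 5.2 Proof of Corollary 3.1

Take $\eta=\varepsilon/\max\{10^{10},c\}$. Then $n^{c\eta}\le n^\varepsilon$, and $n^{3\eta}\ln n$ is at most $n^\varepsilon$ times a constant depending on $\varepsilon$. The regret bound follows from the definition of $\mathcal B_\eta$. ∎

### 5.3 Proof of Proposition 3.1

The function $E_i$ is a quadratic whose coefficients are updated in $O(d^2)$ operations, which gives the cost. For the regret, consider a phase with rounds $1,\dots,t$. Put $\lambda=B^{-2}$ and $\kappa_i=a_i^TS_{i-1}^{-1}a_i$.

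**Upper bound on the forecaster's loss.** Let
$$H_i(\theta)=\frac\lambda2\|\theta\|^2+\sum_{j\le i}\Big(c_j+g_j^T(\theta-\tilde\theta_{j-1})+\tfrac12\big(a_j^T(\theta-\tilde\theta_{j-1})\big)^2\Big).$$
By induction, $\tilde\theta_i$ minimizes $H_i$, and
$$H_i(\tilde\theta_i)=H_{i-1}(\tilde\theta_{i-1})+c_i-\tfrac12\|g_i\|^2_{S_i^{-1}} .$$
We claim that
$$\hat\ell_i\le c_i-\tfrac12\|g_i\|^2_{S_{i-1}^{-1}}+12r\ln(2n)\,\kappa_i .$$
If $s_i\le1$, this follows from Lemma 6.2, because $6r\kappa_i=\ell''(m_i)s_i^2$. If $s_i>1$ and the prediction is right, all terms vanish. If it is wrong, then $\hat\ell_i=\ln(2n)$, $\|g_i\|^2_{S_{i-1}^{-1}}=1/4$ and $6r\kappa_i=1$, and the claim holds again.

Since $\kappa_i\le1$ and $\|a_i\|\le R$,
$$\sum_i\kappa_i\le2\ln\det(S_t/\lambda)\le2d\ln(1+nB^2R^2/d).$$
As $S_i\succeq S_{i-1}$, the definition of $r$ now gives
$$\sum_{i\le t}\hat\ell_i\le H_t(\tilde\theta_t)+\frac{r^2}4-1. \tag{9}$$

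**The iterates stay close.** The function $\sqrt{E_i}$ is the Euclidean norm of an affine map whose linear part has Gram matrix $S_i$. We have $E_t(\tilde\theta_{t-1})=E_{t-1}(\tilde\theta_{t-1})<r^2$ and $\|\tilde\theta_t-\tilde\theta_{t-1}\|_{S_t}\le1$. Hence $\sqrt{E_t(\tilde\theta_t)}\le r+1$. Using $E_{i-1}\le E_t$, we get for $i\le t$
$$\|\tilde\theta_t-\tilde\theta_{i-1}\|_{S_{i-1}}\le\sqrt{E_{i-1}(\tilde\theta_t)}+\sqrt{E_{i-1}(\tilde\theta_{i-1})}\le3r .$$
So $\Delta_i=x_i^T(\tilde\theta_t-\tilde\theta_{i-1})$ satisfies $|\Delta_i|\le3rs_i$.

**Lower bound on the comparator's loss.** Let $\nu_i=a_i^T(\tilde\theta_t-\tilde\theta_{i-1})$. We show that, for all $\theta$,
$$\ell_i(\theta)\ge c_i+(g_i+\nu_ia_i)^T(\theta-\tilde\theta_{i-1})-\frac{\nu_i^2}4. \tag{10}$$
If $s_i\le1$, apply Lemma 6.1 with $a=|\Delta_i|/(6r)\le1/2$, and note that $\ell''(m_i)a^2=\nu_i^2/(6r)\le\nu_i^2/4$. If $s_i>1$ and the prediction is right, (10) reads $\ell_i\ge0$. If it is wrong, then $g_i+\nu_ia_i=-\alpha y_ix_i$ for some $\alpha\in[0,1/s_i]\subset[0,1]$. In this case (10) follows from $\ell(z)\ge-\alpha z$ and $y_im_i\le0$.

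Consider the affine function
$$A(\theta)=\sum_{i\le t}\Big(c_i+(g_i+\nu_ia_i)^T(\theta-\tilde\theta_{i-1})-\frac{\nu_i^2}2\Big).$$
It is tangent to $H_t-\frac\lambda2\|\cdot\|^2$ at $\tilde\theta_t$, and $\nabla H_t(\tilde\theta_t)=0$. For $\|\theta\|\le B$, therefore,
$$A(\theta)=H_t(\tilde\theta_t)+\frac\lambda2\|\tilde\theta_t\|^2-\lambda\tilde\theta_t^T\theta\ge H_t(\tilde\theta_t)+\frac\lambda4\|\tilde\theta_t\|^2-1 .$$
Summing (10) gives
$$\sum_{i\le t}\ell_i(\theta)\ge A(\theta)+\frac14\sum_{i\le t}\nu_i^2\ge H_t(\tilde\theta_t)+\frac14E_t(\tilde\theta_t)-1 .$$

With (9), the regret of the phase is at most $\big(r^2-E_t(\tilde\theta_t)\big)/4$. This is nonpositive for a completed phase, and at most $r^2/4$ for the last one. ∎

## 6 Useful results on the logistic loss and on log-concave laws

### 6.1 Two inequalities for the logistic loss

The first inequality is a consequence of the self-concordance property used by Bach (2010).

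**Lemma 6.1.** *For $m,z\in\mathbb R$ and $a\in[0,1]$,*
$$\ell(z)-\ell(m)-\ell'(m)(z-m)\ge\ell''(m)\big(a|z-m|-a^2\big).$$

*Proof.* Since $|\ell'''|\le\ell''$, we have $\ell''(z)\ge\ell''(m)e^{-|z-m|}$. Integrating twice, the left-hand side is at least $\ell''(m)(e^{-u}-1+u)$, where $u=|z-m|$. For $a<1$, the tangent to $e^{-u}$ at the point $-\ln(1-a)\ge a$ gives $e^{-u}\ge(1-a)(1+a-u)$. This also holds for $a=1$. Hence $e^{-u}-1+u\ge au-a^2$. ∎

**Lemma 6.2.** *For $m\in\mathbb R$, $v\in[0,1]$ and $y\in\{-1,1\}$,*
$$-\ln P_{m,v}(y)\le\ell(ym)-v\,\sigma(-ym)^2+2v\,\ell''(m).$$

*Proof.* We have $e^u\le1+2u$ on $[0,1]$, and $\sum_y\sigma(ym)\sigma(-ym)^2=\ell''(m)$. The normalizing constant of $P_{m,v}$ is therefore at most $1+2v\ell''(m)$. ∎

### 6.2 Log-concave laws and sampling

Recall that linear images of log-concave laws are log-concave.

**Lemma 6.3.** *Let $Z$ be a real log-concave random variable with mean $0$ and variance $1$. Its density is at most $1$, $\mathbb P(Z\ge0)\ge1/e$, and $\mathbb P(|Z|>u)\le e^{1-u}$ for $u\ge0$. Moreover, $\ln\mathbb E[e^{uZ}]\le6u^2$ for $|u|\le1/2$.*

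*Proof.* The first three facts are in Lovász and Vempala (2007, Section 5). The tail bound gives $\mathbb E|Z|^k\le e\,k!$. Hence $\mathbb E[e^{uZ}]\le1+e\sum_{k\ge2}|u|^k\le1+6u^2$. ∎

**Theorem 6.1 (Lovász and Vempala, 2006, 2007).** *Let $W$ be convex and $A$-Lipschitz on $\mathbb R^d$, with values and gradients given by an oracle, and let $\zeta\in(0,1/2)$. One can draw a point whose law is within total variation distance $\zeta$ of the density proportional to $\exp(-\|u\|^2/2-W(u))$. The number of operations and oracle calls is polynomial in $d$, $\ln(2+A)$ and $\ln(1/\zeta)$.*

This is a special case of their rounding and sampling theorems, whose geometric requirements are met as follows. The mode has norm at most $A$ and can be approximated by the ellipsoid method. The mean squared distance to the mode is at most $d$. The density is within a factor $e$ of its maximum on the ball of radius $1/(2A+2)$ around the mode.

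**Theorem 6.2 (Li et al., 2001; Har-Peled and Sharir, 2011).** *Let $\mathcal H$ be a class of half-spaces with VC dimension $V\ge1$, let $\pi$ be a probability measure, and let $p,\zeta\in(0,1/2)$. There is an absolute constant $C$ such that, with probability at least $1-\zeta$, the empirical measure $\hat\pi$ of $N\ge Cp^{-1}\big(V\ln(1/p)+\ln(1/\zeta)\big)$ independent draws satisfies*
$$|\hat\pi(H)-\pi(H)|\le\tfrac14\max\{\pi(H),p\}\qquad\text{for all }H\in\mathcal H.$$
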